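# The $p$-parity conjecture is invariant under congruences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be an odd prime. We prove that the Mazur–Rubin local constant of two congruent symplectic de Rham representations equals the ratio of their completed root numbers, in every rank and over every $p$-adic field. Consequently, the truth of the $p$-parity conjecture for an abelian variety $A$ over a number field depends only on the semisimplification of $A[p]$. No hypothesis on reduction, ramification or Iwasawa invariants is needed. We also deduce the $p$-parity conjecture for all Hilbert newforms of even weight and trivial central character.

## 1. Introduction

### 1.1 Results

Throughout, $p$ is odd. For an abelian variety $A$ over a number field $F$, let $w(A/F)$ be its root number and $s_p(A)$ the corank of its $p^\infty$-Selmer group. The $p$-parity conjecture says that $w(A/F)=(-1)^{s_p(A)}$.

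**Theorem 1.** *Let $A_1,A_2$ be abelian varieties over a number field $F$ such that $A_1[p]$ and $A_2[p]$ have isomorphic semisimplifications. Then*
$$w(A_1/F)/w(A_2/F)=(-1)^{s_p(A_1)-s_p(A_2)}.$$

The second main theorem of Ahmed and Lim [AL, Theorem 4.2.3] gives this identity for congruent elliptic curves. They assume semistable reduction of the same type above $p$, restrictions on the completions above $p$, $a_v=0$ at supersingular primes above $p$, and that a signed Selmer group is cotorsion with $\mu=0$. Theorem 1 removes all these hypotheses and the restriction on the dimension.

It follows from a local theorem. Let $L/\mathbb Q_p$ be a finite extension, enlarged whenever convenient, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $k$. Write $V^\vee=V^*(1)$. A representation over $L$, $\mathcal O$ or $k$ is *symplectic* if it has a perfect alternating equivariant pairing into $L(1)$, $\mathcal O(1)$ or $k(1)$. For a lattice $T$ put $V=T[1/p]$ and $\bar T=T/\varpi$. Two symplectic lattices are *congruent* if we are given an equivariant isometry $\bar T_1\cong\bar T_2$.

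Let $K/\mathbb Q_\ell$ be finite and let $T$ be a symplectic $G_K$-lattice, de Rham if $\ell=p$. The image $\mathcal F(T)$ of $H^1_f(K,T)$ in $H^1(K,\bar T)$ is Lagrangian for the symmetric Tate pairing. The Mazur–Rubin constant of a congruent pair is
$$\delta(T_1,T_2)=\dim_k \mathcal F(T_1)/(\mathcal F(T_1)\cap\mathcal F(T_2))\pmod 2 .$$
Let $\varepsilon(V)=\pm1$ be the root number of the Weil–Deligne representation of $V$. For $\ell=p$ put
$$\varepsilon_H(V)=(-1)^{\sum_{i>0}i\dim_L\mathrm{gr}^iD_{\rm dR}(V)},\qquad \hat\varepsilon(V)=\varepsilon_H(V)\,\varepsilon(V).$$

**Theorem 2.** *For every finite extension $K/\mathbb Q_p$ and all congruent symplectic de Rham $G_K$-lattices $T_1,T_2$,*
$$(-1)^{\delta(T_1,T_2)}=\hat\varepsilon(V_1)/\hat\varepsilon(V_2).$$

Now let $V$ be a symplectic representation of $G_F$ that is *geometric*: unramified almost everywhere and de Rham above $p$. Its root number and its parity defect are
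$$\varepsilon(V)=(-1)^{\#\{v\mid\infty\}\dim V/2}\prod_{v\mid p}\hat\varepsilon(V_v)\prod_{v\nmid p\infty}\varepsilon(V_v),$$
$$\operatorname{def}(V)=\varepsilon(V)(-1)^{\chi_f(V)},\qquad \chi_f(V)=\dim H^1_f(F,V)-\dim H^0(F,V).$$
The $p$-parity conjecture for $V$ says that $\operatorname{def}(V)=1$. Let $\Sigma(V)$ be the set of irreducible constituents $\tau\cong\tau^\vee$ of the reduction of $V$ over $\bar{\mathbb F}_p$ that occur with odd multiplicity.

**Theorem 3.** *For every number field $F$, the sign $\operatorname{def}(V)$ depends only on $\Sigma(V)$. It equals $1$ if $\Sigma(V)$ is empty.*

**Corollary 4.** *The $p$-parity conjecture holds in the following cases.*

1. *$A$ is an abelian variety over any number field and $A[p]^{\rm ss}\cong M\oplus M^\vee$ for some Galois module $M$.*
2. *$V$ is the self-dual representation attached to a Hilbert newform of even weights $\ge2$ and trivial central character, over any totally real field.*
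3. *$p=3$ and $V=\mathrm{Sym}^{2j+1}(V_3E)(-j)$, where $j\ge0$ and $E$ is an elliptic curve over a totally real field.*

Section 6 also gives the $\lambda$-invariant formula of [AL] modulo $2$, without assuming $\mu=0$ or equal reduction types. We do not extend its exact form.

### 1.2 Previous results

The relation between $\delta$ and root numbers was predicted by Mazur and Rubin [MR]. We use three published theorems.

* **(G1)** [MR], [Ne1]. For congruent geometric symplectic $G_F$-lattices, $\chi_f(V_1)-\chi_f(V_2)\equiv\sum_{v\nmid\infty}\delta(T_{1,v},T_{2,v})\pmod 2$.
* **(G2)** [Ne2]. For $\ell\ne p$, $(-1)^{\delta(T_1,T_2)}=\varepsilon(V_1)/\varepsilon(V_2)$.
* **(G3)** [Ne3]. For odd $p$, the $p$-parity conjecture holds for Hilbert newforms of parallel weight two and trivial central character, and for elliptic curves over totally real fields.

To our knowledge, the strongest earlier results towards Theorems 2 and 3 are these.

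* Nekovář [Ne3] proved Theorem 2 for representations that become Barsotti–Tate over a tamely ramified abelian extension.
* Burungale, Kobayashi, Nakamura and Ota [BKNO] found the formulation with $\hat\varepsilon$ and proved it for $K=\mathbb Q_p$ in rank two. They deduced congruence invariance in rank two when $p$ splits completely in $F$. They also deduced Corollary 4(2) when $p$ splits completely and the residual representation is irreducible; see also [JN].
* Garai, Jha and Shekhar [GJS] proved congruence invariance in any rank for pure Panchishkin representations with congruent filtrations, assuming cotorsion and $\mu=0$.

Corollary 4(1) was known for elliptic curves [Ce], and for abelian varieties with a suitable isogeny under local hypotheses [CFKS]. For elliptic curves with isomorphic $2$-torsion, the analogue of Theorem 1 at $p=2$ is due to Green and Maistret [GM].

### 1.3 Method

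We attach to a de Rham $(\varphi,\Gamma)$-module $D$ an invariant $U(D)$. It compares two trivializations of the determinant of Iwasawa cohomology, one at the centre of weight space and one near its boundary, modulo principal units. For congruent lattices, $U$ computes $\delta$. On the other hand, up to an explicit Hodge factor, $U$ depends only on the Weil representation. Symplectic Brauer induction then reduces Theorem 2 to CM representations, where (G3) applies.

The link with Kato's local $\varepsilon$-conjecture comes from [BKNO]. The use of $D^{\psi=0}$ follows Colmez and Nakamura [Na2]. Our change-of-filtration computation is a variant of Nakamura's theorem $\delta(D)$ [Na1]; compare [IN]. Combining Brauer induction with globalization goes back to Deligne [De].

## 2. Preliminaries on $(\varphi,\Gamma)$-modules

In §§2–4 the base field is $\mathbb Q_p$. Let $\mathcal R$ be the Robba ring over $L$ in the variable $\pi$, and let $t=\log(1+\pi)$. Let $\Gamma=\{\sigma_a:a\in\mathbb Z_p^\times\}$, with torsion subgroup $\Delta$ and cyclotomic character $\chi$. Put
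$$\gamma=\sigma_{\exp(p)},\qquad X=\gamma-1,\qquad \Lambda=\mathcal O[[X]],\qquad \nabla=p^{-1}\log(1+X).$$
Let $\mathcal H$ be the ring of power series in $X$ converging on the open unit disc. Let $\iota$ be the involution $\gamma\mapsto\gamma^{-1}$. For a Laurent series $f(z)$, write $\operatorname{Res}f=\operatorname{res}(f\,dz/(1+z))$.

For a $(\varphi,\Gamma)$-module $D$ of rank $d$, let $D^{[\rho,1)}$ be its model on $\rho\le|\pi|<1$. Let $D_\alpha$ be $D$ with $\varphi$ multiplied by $\alpha$, and write $T_\alpha$ for the corresponding unramified twist of a lattice. A *universal constant* is a nonzero scalar independent of the module.

### 2.1 De Rham modules

Put $L_m=L\otimes\mathbb Q_p(\mu_{p^m})$ and let $\mathrm{loc}_m$ be the localization map $\varphi^{-m}$. By [Be], de Rham $(\varphi,\Gamma)$-modules are equivalent to filtered $(\varphi,N,G_{\mathbb Q_p})$-modules, and the étale ones are the weakly admissible ones. Changing the filtration changes $D$ inside $D[1/t]$:
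$$D=\{x\in D[1/t]:\ \mathrm{loc}_m x\in \mathrm{Fil}^0(L_m((t))\otimes D_{\rm dR}(D))\text{ for }m\gg0\}.$$

Let $r(D)$ be the semisimplified Weil representation and $t_H(D)$ the sum of the filtration jumps. Thus $r(\mathcal R(1))=|\cdot|$ and $t_H(\mathcal R(1))=-1$. For a Weil representation $r$, let $N(r)$ be the corresponding module with zero monodromy and all jumps equal to $0$.

The module $\det D$ has a generator $e_D$ that is an eigenvector for $\varphi$ and $\Gamma$, unique up to $L^\times$. Put
$$\ell(D)=L\,t^{t_H(D)}e_D .$$
This line depends only on $D[1/t]$, and $\sigma_{-1}$ acts on it by $\det r(D)(-1)$. For large $m$, the map $\mathrm{loc}_m\varphi^m$ identifies $L_m\otimes\ell(D)$ with $L_m\otimes\det D_{\rm dR}(D)$. Fix an embedding $\mathbb Q_p(\mu_{p^\infty})\to\bar L$. For $L$ large we obtain
$$\ell(D)\cong\det D_{\rm dR}(D),\tag{2.1}$$
compatibly with exact sequences, duals, twists and changes of filtration.

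Call $D$ *generic* if it is de Rham and no constituent of $r(D)$ is a character $\theta$ of $\mathbb Q_p^\times$ with $\theta(p)\in p^{\mathbb Z}$. For any de Rham $D$, the twist $D_\alpha$ is generic for all $\alpha\neq1$ close to $1$.

If $D$ is generic, then $H^0$ vanishes for every twist of $D$ by a character of $\Gamma$. Indeed, the saturation of the submodule generated by a nonzero invariant would give a forbidden constituent. By Tate duality [Li], $H^2$ vanishes too.

### 2.2 Iwasawa cohomology

Put $H(D)=D^{\Delta,\psi=1}$. Since $\psi$ improves convergence, $H(D_\alpha)\subset D^{[\rho,1)}$ for $\rho$ close to $1$, uniformly in $\alpha$.

The complex $\psi-1:D^\Delta\to D^\Delta$ is perfect over $\mathcal H$, and its specializations compute the cohomology of the twists of $D$ by characters of $\Gamma/\Delta$ [KPX, §4.4]. Hence, for generic $D$:

* $\psi-1$ is surjective on $D^\Delta$, so $H$ is exact on generic modules;
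* $H(D)$ is free of rank $d$ over $\mathcal H$;
* its fibres are the groups $H^1$ of the twists, and in particular $H(D)/X=H^1(D)$.

For a lattice $T$, the Iwasawa cohomology over the cyclotomic $\mathbb Z_p$-extension is computed by $\psi-1$ on $D(T)^\Delta$. Moreover $H^1_{\rm Iw}(T)\subset D^\dagger(T)$ [CC]. Extending scalars to $\mathcal H$ gives the complex above.

Identify the module underlying $\mathcal R(1)$ with $\mathcal R$. Let $\langle\,,\rangle:D\times D^\vee\to\mathcal R$ be the natural pairing, and put $\{x,y\}=\operatorname{Res}\langle x,y\rangle$. The pairing $\{\,,\}$ is invariant under $\varphi$ and $\Gamma$.

By [KPX, Theorem 3.1.1], $X$ is bijective on $(D^{[\rho,1)})^{\Delta,\psi=0}$ for $\rho$ close to $1$, and the Robba ring in $X$ acts on $D^{\Delta,\psi=0}$. The Iwasawa pairing $h:H(D)\times H(D^\vee)\to\mathcal H$ is defined by
$$\operatorname{Res}(f\,h(x,y))=\{f\cdot(1-\varphi)x,\ (1-\varphi)y\}\qquad(f\in L[X^{\pm1}]).\tag{2.2}$$
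It is linear in $x$ and $\iota$-semilinear in $y$. Up to a universal constant, it specializes to the Tate pairings [KPX, Proposition 4.2.9]. So it is perfect for generic $D$.

### 2.3 Exponentials

Let $D$ be generic and put $\mathfrak t(D)=D_{\rm dR}(D)/\mathrm{Fil}^0$. We use the following formulas from [Na1, §§2.3–2.5].

* For $v\in D_{\rm dR}(D)$, choose $z\in D[1/t]^\Delta$ with $\mathrm{loc}_mz\equiv v \bmod \mathrm{Fil}^0$ for $m\gg0$. Since $\psi-1$ is surjective on $D^\Delta$, we may arrange that $\psi z=z$. Then $\exp(v)$ is the class of $Xz\in H(D)$.
* For $x\in H(D)$, $\exp^*(x)$ is the normalized trace, from $L_m$ to $L$, of the constant term of $\mathrm{loc}_mx$.

Up to universal constants, $\exp^*$ is adjoint to the exponential of $D^\vee$, and both maps agree with those of Bloch and Kato in the étale case.

Since $D_{\rm cris}(D)^{\varphi=1}=0$, the map $\exp$ is injective on $\mathfrak t(D)$. Duality and a dimension count give an exact sequence
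$$0\to\mathfrak t(D)\xrightarrow{\exp}H^1(D)\xrightarrow{\exp^*}\mathrm{Fil}^0D_{\rm dR}(D)\to0 .$$
Choose a section $s$ of $\exp^*$ and a projection $\mathrm{pr}$ of $D_{\rm dR}(D)$ onto $\mathrm{Fil}^0$. The determinant of $\exp+s\circ\mathrm{pr}:D_{\rm dR}(D)\to H^1(D)$ is independent of these choices. With (2.1) it gives
$$\ell(D)\cong\det H^1(D).\tag{2.3}$$
This is compatible with exact sequences, because $s$ and $\mathrm{pr}$ can be chosen to preserve a subobject.

## 3. An invariant at the boundary of weight space

### 3.1 Construction

Let $\rho\in(1/p,1)$ with $\rho\notin p^{\mathbb Q}$, and let $n\geq1$. Let $\mathcal E$ be the ring of Laurent series in $\pi$ converging at radius $\rho$. Let $\mathcal E'$ be the ring of Laurent series in $X$ converging at radius $\rho^{1/p^{n-1}}$. Both are fields, because a nonzero element $f$ has a unique dominant monomial. We call its exponent $\deg f$.

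Write $f\approx g$ if $|f/g-1|<1$, and put $\mathbb G=\mathcal E'^\times/\!\approx$. Since $p$ is odd, $-1\ne1$ in $\mathbb G$. A nonzero $f\in\mathcal H$ has $\deg f\ge0$. If $\deg f=0$, for example if $f$ is a unit, then $f\approx f(0)$.

The substitution $f^\natural=f((1+X)^{p^{n-1}}-1)$ is an isometric embedding $\mathcal E\to\mathcal E'$, and
$$\mathcal E'=\bigoplus_{0\le b<p^{n-1}}(1+X)^b\mathcal E^\natural,\qquad t^\natural=p^n\nabla .$$

Put $D^{[\rho]}=D^{[\rho,1)}\otimes\mathcal E$. Inside $D^{[\rho^{1/p^n}]}$ define
$$W(D)=\Big(\bigoplus_{a\in(\mathbb Z/p^n)^\times}(1+\pi)^a\varphi^nD^{[\rho]}\Big)^{\Delta},\qquad \mathsf w(x)=\sum_{\sigma\in\Delta}\sigma\big((1+\pi)\varphi^nx\big).$$
Then $W(D)=\bigoplus_{0\le b<p^{n-1}}\gamma^b\,\mathsf w(D^{[\rho]})$, and $1-\varphi$ maps $H(D)$ to $W(D)$.

**Convention.** Each argument in §§3–4 involves finitely many modules and bases, together with their twists by $\alpha\in1+\varpi\mathcal O$. We take $\rho$ close to $1$, and then $n$ large. These choices are uniform in $\alpha$: twisting preserves $W(D)$ and the $\Gamma$-action, and multiplies $\mathsf w$ by $\alpha^n\approx1$. When $\alpha$ must be close to $1$, it is chosen last.

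**Lemma 3.1.** *Let $(e_i)$ be a basis of $D^{[\rho]}$.*

(a) *$W(D)$ is an $\mathcal E'$-vector space with basis $(\mathsf w(e_i))$, on which $1+X$ acts as $\gamma$. If $(e'_i)$ is another basis and $\bigwedge e_i'=f\bigwedge e_i$, then $\bigwedge\mathsf w(e'_i)\approx f^\natural\bigwedge\mathsf w(e_i)$.*

(b) *If $D$ is generic, $1-\varphi$ induces $H(D)\otimes\mathcal E'\cong W(D)$. The resulting pairing on $W(D)\times W(D^\vee)$ satisfies $\operatorname{Res}(f\,h(x,y))=\{fx,y\}$. For a basis $(e_j^\vee)$ of $(D^\vee)^{[\rho]}$,*
$$\det h(\mathsf w e_i,\mathsf w e_j^\vee)\approx(p-1)^d\det\big(\langle e_i,\sigma_{-1}e_j^\vee\rangle\big)^\natural .$$

*Proof.* (a) Give $D^{[\rho]}$ the supremum norm in the basis $(e_i)$. Write $\exp(p^n)=1+p^nb_n$, so that $b_n\to1$. Then
$$(\gamma^{p^{n-1}}-1)\mathsf w(x)=\mathsf w(Ax),\qquad A=(1+\pi)^{b_n}\gamma^{p^{n-1}}-1 .$$
The operator $\gamma^{p^{n-1}}$ tends to $1$ in norm. Indeed its matrix tends to the identity, and $\gamma^{p^{n-1}}(\pi^j)/\pi^j\to1$ uniformly in $j\in\mathbb Z$.

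Hence $\|A-\pi\|\le\eta_n\rho$ with $\eta_n\to0$. It follows that $\|A^j-\pi^j\|\le\eta_n\rho^j$ for all $j\in\mathbb Z$, and so
$$\|f(A)-f(\pi)\|\le\eta_n|f|\qquad(f\in\mathcal E).\tag{3.1}$$
In coordinates, the map $\Theta:(f_i)\mapsto\sum f_i(A)e_i$ is within $\eta_n$ of the identity. It is therefore bijective, and its inverse is also within $\eta_n$ of the identity. Setting $f^\natural\mathsf w(x)=\mathsf w(f(A)x)$ gives both assertions.

(b) By continuity, $1-\varphi$ is $\mathcal H$-linear and (2.2) holds in $W(D)\times W(D^\vee)$ for all $f\in\mathcal E'$. Since $h$ is perfect, $H(D)\otimes\mathcal E'\to W(D)$ is injective. It is bijective by (a). The residue formula follows from $\{fx,y\}=\{x,f^\iota y\}$.

The summand of index $a$ in the definition of $W$ pairs only with the summand of index $-a$. So $\{\gamma^bf^\natural\mathsf w x,\mathsf w y\}$ vanishes for $0<b<p^{n-1}$, and equals $(p-1)\{f(A)x,\sigma_{-1}y\}$ for $b=0$. Likewise $\operatorname{Res}((1+X)^bf^\natural)$ vanishes for $0<b<p^{n-1}$ and equals $\operatorname{Res}f$ for $b=0$. Thus
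$$h(\mathsf wx,\mathsf wy)=g^\natural,\quad\text{where}\quad\operatorname{Res}(fg)=(p-1)\{f(A)x,\sigma_{-1}y\}\ \text{ for all }f\in\mathcal E.\tag{3.2}$$
By (3.1), $g\to(p-1)\langle x,\sigma_{-1}y\rangle$ as $n\to\infty$. ∎

For $v=\bigwedge e_i$, write $\mathsf w(v)=\bigwedge\mathsf w(e_i)$, and extend this $L$-linearly to $Lv$. By (a), it is independent of the basis up to $\approx$.

**Definition.** Let $D$ be generic and $0\ne v\in\ell(D)$. Choose a generator $\mathbf e$ of $\det H(D)$ whose value at $X=0$ corresponds to $v$ under (2.3). Define $U(D)\in\mathbb G$ by
$$\mathbf e\approx U(D)\,\mathsf w(v)\quad\text{in }\det W(D).$$
This does not depend on $v$ or $\mathbf e$.

### 3.2 Formal properties

**Proposition 3.2.** *For generic modules the following hold.*

(i) *$U$ is multiplicative in short exact sequences.*

(ii) *Let $D'\supset D$ be obtained by enlarging $\mathrm{Fil}^j$ by one dimension, leaving the other steps unchanged. Then $U(D)=(\nabla/j)\,U(D')$ if $j\ne0$, and $U(D)=p\nabla\,U(D')$ if $j=0$.*

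(iii) *$U(D)\,U(D^\vee)^\iota=c\,\det r(D)(-1)\,\nabla^d$, where $c\in L^\times$ depends only on $n$, $d$ and $\dim\mathfrak t(D)$.*

(iv) *$U(D_\alpha)=U(D)$ for $\alpha$ close to $1$.*

*Proof.* (i) The functors $H$ and $W$ are exact, and (2.3) is multiplicative. Compute $\mathsf w(v)$ in a basis adapted to the submodule.

(ii) As $t$ is invertible in $\mathcal E$, the two modules have the same $W$, $\mathsf w$ and $\ell$. Localization gives
$$D'/D=\varinjlim_{m_0}\prod_{m\ge m_0}L_mt^{-j}.$$
So $\nabla+j$ kills $D'/D$, and hence kills $H(D')/H(D)$.

The $\varphi$-invariants of $D'/D$ are $\bigcup_m L_mt^{-j}$. This space contains exactly once each character of $\Gamma$ that is $\chi^{-j}$ times a character of finite order. By the long exact cohomology sequence, $H(D)\to H(D')$ has a one-dimensional kernel on the fibre at each zero of $\nabla+j$. These zeros are simple. Therefore, if $\mathbf e'$ generates $\det H(D')$, then $(\nabla+j)\mathbf e'$ generates $\det H(D)$.

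Suppose $j\neq0$. Then $H^1(D)\to H^1(D')$ is an isomorphism compatible with $\exp$ and $\exp^*$. So $j^{-1}(\nabla+j)\mathbf e'$ and $\mathbf e'$ correspond to the same $v$. Also $\nabla+j\approx\nabla$, because $|\nabla|=p^n|t|>1$ for large $n$.

Suppose $j=0$. Write the new $\mathrm{Fil}^0$ as $\mathrm{Fil}^0\oplus Lv_1$. The element $z$ defining $\exp_D(v_1)=[Xz]$ lies in $H(D')$, and $\exp^*(z)\equiv v_1 \bmod \mathrm{Fil}^0$. Choose $x_2,\dots,x_d\in H(D)$ so that some lift the exponentials of a basis of a complement of the new $\mathrm{Fil}^0$, and the others map under $\exp^*$ to a basis of the old $\mathrm{Fil}^0$. At $X=0$, the elements
$$Xz\wedge x_2\wedge\dots\wedge x_d\in\det H(D),\qquad z\wedge x_2\wedge\dots\wedge x_d\in\det H(D')$$
correspond to the same nonzero $v$. Since $p\nabla=X+O(X^2)$, the generators $p\nabla\mathbf e'$ and $\mathbf e'$ also correspond to the same element of $\ell(D)$.

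(iii) Choose bases with $v=\bigwedge e_i\in\ell(D)$ and $\langle e_i,e_j^\vee\rangle=t^{-1}\delta_{ij}$. Then $v^\vee=\bigwedge e_j^\vee\in\ell(D^\vee)$ is dual to $v$. Let $\mathbf e,\mathbf e^\vee$ be corresponding generators.

Their pairing under $\det h$ is a unit of $\mathcal H$, so it is $\approx$ its value at $0$. By the adjointness of $\exp$ and $\exp^*$, this value depends only on $d$ and $\dim\mathfrak t(D)$. By Lemma 3.1(b), the same pairing is
$$\approx U(D)\,U(D^\vee)^\iota\,(p-1)^d\det r(D)(-1)\,(p^n\nabla)^{-d}.$$

(iv) Any two filtrations are connected by steps as in (ii) and their inverses. So we may assume that all jumps are $0$. Then (2.3) is given by $\det\exp^*$.

Let $\mathbf D=D\,\hat\otimes\,L\langle Y/\varpi\rangle$, with $\varphi$ multiplied by $1+Y$. The module $\mathbf D^\Delta/(\psi-1)$ is finite over $L\langle Y/\varpi\rangle$ [KPX, §3.3], and its fibre at $Y=0$ is zero. Thus $Y$ acts on it surjectively, hence bijectively. By the snake lemma, a basis of $H(D)$ lifts to $\mathbf D^{\Delta,\psi=1}$.

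Specializing gives $x_i(\alpha)\in H(D_\alpha)$ whose images in $W(D)$, and under $\exp^*$, are continuous in $\alpha$. Similarly we get $y_j(\alpha)\in H((D_\alpha)^\vee)$.

Write $\bigwedge x_i(\alpha)=q_\alpha\mathbf e_\alpha$, with $\mathbf e_\alpha$ a generator and $q_\alpha\in\mathcal H$. Then $q_\alpha$ divides $\det h(x_i(\alpha),y_j(\alpha))$ in $\mathcal H$. The pairing on $W(D)\times W(D^\vee)$ is independent of $\alpha$, so this determinant tends in $\mathcal E'$ to a unit of $\mathcal H$. For $\alpha$ close to $1$ it follows that $\deg q_\alpha=0$, so $q_\alpha\approx q_\alpha(0)$. We may therefore compute $U(D_\alpha)$ using $\bigwedge x_i(\alpha)$ in place of a generator, and continuity gives (iv). ∎

### 3.3 Congruences

Write $\mathcal L(T)=\det_\Lambda^{-1}R\Gamma_{\rm Iw}(T)$. Its reduction modulo $\varpi$ is $\det^{-1}R\Gamma_{\rm Iw}(\bar T)$, and its reduction modulo $X$ is $\det^{-1}R\Gamma(\mathbb Q_p,T)$.

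**Proposition 3.3.** *Let $T_1,T_2$ be de Rham lattices with the same reduction $\bar T$. Choose bases $e^{(i)}$ of $D^\dagger(T_i)$ with the same reduction. Let $\alpha\in1+\varpi\mathcal O$ be such that both twists are generic, and let $\mathbf e_i$ be generators of $\mathcal L(T_{i,\alpha})$ with the same reduction modulo $\varpi$. If $\mathbf e_i=g_i\bigwedge_j\mathsf w(e^{(i)}_j)$, then $g_1\approx g_2$.*

*Proof.* Let $S\subset\mathcal E$ and $S'\subset\mathcal E'$ be the closed subrings of series with coefficients in $\mathcal O$. Then $S/\varpi=k((\pi))$ and $S'/\varpi=k((X))$. For $\rho$ close to $1$, our bases are bases on $[\rho,1)$, and $\Gamma$ acts by matrices over $S$. The map $\Theta$ of Lemma 3.1 preserves $S^d$ and is within $\eta_n<1$ of the identity. So it is bijective on $S^d$, and hence also modulo $\varpi$.

For $x\in H^1_{\rm Iw}(T_{i,\alpha})$ we have
$$(1-\varphi)x=\sum_b\gamma^b\mathsf w(x_b),\qquad x_b=\psi^n\big((1+\pi)^{-1}\gamma^{-b}(1-\varphi)x\big).$$
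Each $x_b$ is integral and converges on $[\rho,1)$. Applying $\Theta^{-1}$ shows that $(1-\varphi)x$ has coordinates in $S'$ with respect to the $\mathsf w(e_j^{(i)})$.

Modulo $\varpi$, these coordinates are given by the same formulas applied to $D(\bar T)$. They define a map $H^1_{\rm Iw}(\bar T)\to k((X))^d$ that is independent of $i$. Its kernel lies in the finite group $D(\bar T)^{\varphi=1}$.

By genericity, $H^2_{\rm Iw}(T_{i,\alpha})$ is finite and $H^1_{\rm Iw}(T_{i,\alpha})$ is torsion-free. So over the principal ideal domain $\Lambda[1/X]$, the Iwasawa complex is a free module of rank $d$ in degree one. Since $X\in S'^\times$, taking determinants gives
$$g_i\in S',\qquad \bar g_1=\bar g_2\neq0 .$$

Apply the same construction to the dual lattice and dual basis, obtaining $g_i^\vee\in S'$. The Gram determinant $G$ of $h$ on the two $\mathsf w$-bases lies in $S'$, by (3.2). The product $g_i(g_i^\vee)^\iota G$ lies in $\mathcal H^\times=L^\times\Lambda^\times$. Hence $g_i$ is a unit of $S'[1/p]$. As $\varpi$ is prime in $S'$ and does not divide $g_i$, it is a unit of $S'$.

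Finally, let $g\in S'^\times$ and let $\bar g$ have $X$-adic valuation $j$. Then $|g|\ge|X|^j$ and $|g^{-1}|\ge|X|^{-j}$, so equality holds. Thus the dominant monomial of $g$ reduces to the leading term of $\bar g$. This proves $g_1\approx g_2$. ∎

### 3.4 Hyperbolic modules

**Lemma 3.4.** *For generic $D$, $\deg U(D)=-t_H(D)\deg\nabla$.*

*Proof.* Put $m(D)=\deg U(D)+t_H(D)\deg\nabla$. This is the degree of the ratio $\mathbf e/\mathsf w(e_D)$. By Proposition 3.2, $m$ is an additive function of $r(D)$, and $m(D)+m(D^\vee)=0$. We show that $m=0$ in three steps.

*Crystalline modules.* By additivity, assume $D=\mathcal Re_D$ with $\varphi e_D=\beta e_D$ and $\beta\notin p^{\mathbb Z}$. Let $\mathcal R^+\subset\mathcal R$ be the subring of power series. The operator $1-\beta\varphi$ is bijective on
$$\mathcal R^+=\bigoplus_{j<J}Lt^j\oplus\pi^J\mathcal R^+,$$
since for large $J$ the geometric series converges on the last summand. So $\mathsf w(e_D)=(1-\varphi)x$ with $x\in(\mathcal R^+e_D)^\Delta$. Applying $\psi$ shows that $x\in H(D)$. Hence $m(D)\le0$. Likewise $m(D^\vee)\le0$, so $m(D)=0$.

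*Étale modules.* After enlarging $L$, choose a lattice whose reduction is a direct sum of absolutely irreducible representations. Each summand is induced from a character over an unramified extension, and so has a crystalline lift. After an unramified twist congruent to $1$, the lift is generic. Apply Proposition 3.3 to the lattice and this lift, using bases whose top exterior products are eigenvectors. It shows that $m(D)=0$.

*The general case.* It suffices to treat an irreducible generic Weil representation $\theta$. Let $J_f$ be the unramified representation on which Frobenius is a unipotent Jordan block of size $f$. Choose $f$ so that the Newton number of $\theta\otimes J_f$ is an integer.

This representation has finitely many subobjects, all of the same slope. Give it a filtration with at most two consecutive jumps, with Hodge number equal to the Newton number, and in general position with respect to these subobjects. It is weakly admissible, because a general $a$-dimensional subspace of a $d$-dimensional space meets a given $d'$-dimensional subspace in dimension $\max(0,a+d'-d)\le ad'/d$. The étale case now gives $f\,m(N(\theta))=0$. ∎

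Put $P(r)=N(r)\oplus N(r)^\vee$.

**Lemma 3.5.** *There is $\kappa\in\mathbb G$, depending only on $\rho$ and $n$, such that $U(P(r))=\kappa^{\dim r}\det r(-1)$ for generic $r$.*

*Proof.* By Lemma 3.4, $U(N(r))$ is represented by a constant, so it is fixed by $\iota$. Applying $\iota$ to Proposition 3.2(iii) shows that $U(P(r))\det r(-1)$ depends only on $\dim r$. It is also multiplicative in $r$. ∎

## 4. A first case of Theorem 2

Let $\nu(V)$ be the algebraic multiplicity of the eigenvalue $1$ of $\varphi$ on $D_{\rm cris}(V)$.

**Proposition 4.1.** *Let $T_1,T_2$ be congruent symplectic de Rham $G_{\mathbb Q_p}$-lattices, with $(\varphi,\Gamma)$-modules $D_1,D_2$ over $\mathcal R$. For $\alpha\ne1$ close to $1$,*
$$U(D_{1,\alpha})/U(D_{2,\alpha})=(-1)^{\delta(T_1,T_2)+\nu(V_1)+\nu(V_2)} .$$

*Proof.* **Step 1: reduction to a claim.** For a Lagrangian $\mathcal F\subset H^1(\bar T)$, choose a basis $(z_i)$ and vectors $z_i^*$ with $(z_i^*,z_j)=\delta_{ij}$. Put
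$$\mathrm{or}(\mathcal F)=\bigwedge z_i\wedge\bigwedge z_i^*\in\det H^1(\bar T).$$
This is independent of the choices. In a suitable hyperbolic basis, a second Lagrangian $\mathcal F'$ is obtained by exchanging $z_i$ with $z_i^*$ for $\dim\mathcal F/(\mathcal F\cap\mathcal F')$ indices. Hence
$$\mathrm{or}(\mathcal F(T_1))=(-1)^{\delta(T_1,T_2)}\,\mathrm{or}(\mathcal F(T_2)).\tag{4.1}$$
Using the duality between $H^0$ and $H^2$, we identify $\det H^1(\bar T)$ with $\det^{-1}R\Gamma(\bar T)$.

Let $T$ be either lattice, of rank $d=2a$. The symplectic form normalizes $e_D\in\det D^\dagger(T)$. The element $t^{-a}e_D$ corresponds to the symplectic volume of $D_{\rm dR}(V)$. Let $b(\alpha)\in\det H^1(V_\alpha)$ be its image under (2.3).

> **Claim.** There is $c(\alpha)\in L^\times$, the same for both lattices, such that for $\alpha\ne1$ close to $1$ the element $c(\alpha)b(\alpha)$ generates $\det^{-1}R\Gamma(T_\alpha)$ and reduces to $(-1)^{\nu(V)}\mathrm{or}(\mathcal F(T))$.

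Grant the claim. Apply Proposition 3.3 with bases whose top exterior products are the $e_{D_i}$. Write $b_i(\alpha)=c_i\mathbf e_i(0)$. Then $U(D_{i,\alpha})=c_ig_i(t^\natural)^a$, so the required ratio is $c_1/c_2$. The claim and (4.1) give its value.

**Step 2: the unramified family.** Let $\mathbf T$ be the unramified twist of $T[[Y]]$ that specializes to $T_\alpha$ at $Y=\alpha-1$. Represent $R\Gamma(\mathbf T)$ by a minimal complex of finite free $\mathcal O[[Y]]$-modules
$$C^0\xrightarrow{\partial}C^1\xrightarrow{\partial}C^2,\qquad C^j\otimes k=H^j(\bar T).$$
Let $C'$ be the base change of $C$ by $1+Y\mapsto(1+Y)^{-1}$. Cup product is represented by a chain map $C\otimes C'\to\mathcal O[[Y]][-2]$. The resulting pairings $C^j\times C'^{\,2-j}\to\mathcal O[[Y]]$ reduce to the Tate pairings, so they are perfect.

Fix a basis $(x_i)$ of $C^0$, hence of $C'^{\,0}$, and let $(x_i^*)$ be the dual basis of $C^2$. These bases identify $\det^{-1}C$ with $\det C^1$, lifting the identification in Step 1.

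**Step 3: the exponential in the family.** Put $R=\mathcal O[[Y]][1/p]$. Consider the complex
$$E^0=D_{\rm cris}(V)\otimes R\xrightarrow{\ \partial\ } E^1=(D_{\rm cris}(V)\oplus\mathfrak t(V))\otimes R,\qquad \partial x=((1-(1+Y)\varphi)x,\ \bar x).$$
We construct a chain map $j:E\to C\otimes R$ specializing to the Bloch–Kato maps $R\Gamma_f(V_\alpha)\to R\Gamma(V_\alpha)$.

For large $q$, put $B_0=t^{-q}B_{\rm cris}^+$ and $B_1=B_0\oplus t^{-q}B^+_{\rm dR}/B^+_{\rm dR}$. The fundamental sequence
$$0\to V\to B_0\otimes V\to B_1\otimes V\to0$$
is an exact sequence of Banach representations [Fo1, 5.3.7]. By the open mapping theorem, it stays exact on passing to power series in $Y$ with bounded coefficients. Twist the Galois action as for $\mathbf T$. Multiplication by a period in $W(\bar{\mathbb F}_p)[[Y]]^\times$ of the twisting character maps $E^0$ and $E^1$ into the invariants of the middle and right terms.

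Choose an $R$-linear lift $x\mapsto\tilde x$ of $E^1$ to the middle term. The formulas $j^1(x)=(g\mapsto(g-1)\tilde x)$ and $j^0(y)=\widetilde{\partial y}-y$ define a chain map to the continuous cochains of $\mathbf T$, with $p$ inverted. As $E$ is free, this map lifts up to homotopy to $C\otimes R$. On $\mathfrak t(V)$ it specializes to $\exp$, up to a scalar depending only on $\alpha$.

At $Y=0$, the map $j$ is bijective on $H^0$, and injective on $H^1$ with image $H^1_f(V)$ [BK, §3]. So the complex
$$0\to E^0\to E^1\oplus C^0\to C^1$$
is exact at $Y=0$. Localize at the prime $(Y)$ of $R$. Then $Z=\operatorname{coker}(E^0\to E^1\oplus C^0)$ is a direct summand of $C^1$. Its rank is $a+\operatorname{rk}C^0=\frac12\operatorname{rk}C^1$. Its fibre at $\alpha=1$ consists of the cocycles with class in $H^1_f(V)$.

The cokernel of $C^0\oplus\mathfrak t(V)\to Z$ is the cokernel of $1-(1+Y)\varphi$, which has length $\nu=\nu(V)$. For a basis $(v_l)$ of $\mathfrak t(V)$ we therefore have
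$$z:=\bigwedge\partial x_i\wedge\bigwedge j(v_l)=Y^\nu z_0,$$
where $z_0$ generates $\det Z$.

**Step 4: passage to the limit.** For $\alpha$ close to $1$, the spaces $Z(\alpha)$ and $Z(\alpha^{-1})$ are exact annihilators of each other. Let $z(\alpha^{-1})^*\in\det(C^1(\alpha)_L/Z(\alpha))$ be dual to $z(\alpha^{-1})$.

Let $\alpha\ne1$. By adjointness, $b(\alpha)$ is a constant times $\bigwedge\exp(v_l)\wedge\bigwedge y_l$, where the classes $y_l$ are dual to the classes $\exp(v_l)\in H^1(V_{\alpha^{-1}})$. Choose cocycles $\tilde y_l$ representing them, and cochains $s_i$ with $\partial s_i=x_i^*$. In $\det C^1(\alpha)_L$, the element $b(\alpha)$ is then a constant times
$$z(\alpha)\wedge\bigwedge\tilde y_l\wedge\bigwedge s_i .$$
The $\tilde y_l$ annihilate coboundaries, and the $s_i$ are dual, up to sign, to the $\partial x_i\in C^1(\alpha^{-1})$. Therefore
$$c(\alpha)b(\alpha)=z(\alpha)\wedge z(\alpha^{-1})^*=(-\alpha)^\nu\,z_0(\alpha)\wedge z_0(\alpha^{-1})^*,$$
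where $c(\alpha)$ depends only on $\alpha$, $d$ and $\dim H^0(\bar T)$.

As $\alpha\to1$, the right side tends to $(-1)^\nu z_0(1)\wedge z_0(1)^*$. This limit is unchanged by rescaling $z_0(1)$. So we may take $z_0(1)$ to generate the determinant of the lattice of integral cocycles in $Z(1)$. That lattice is a direct summand of $C^1(1)$ with reduction $\mathcal F(T)$. Hence the limit is an integral generator reducing to $(-1)^\nu\mathrm{or}(\mathcal F(T))$. This proves the claim. ∎

Let $\mathcal W$ be the Grothendieck group of Weil representations of $\mathbb Q_p$ over $\bar L$, modulo the classes $s+s^\vee$. The class of a self-dual representation records which self-dual irreducibles occur in it with odd multiplicity.

**Proposition 4.2.** *Theorem 2 holds if $K=\mathbb Q_p$ and $r(V_1)$, $r(V_2)$ have the same class in $\mathcal W$.*

*Proof.* Write $r_i=r(V_i)=r_0\oplus s_i\oplus s_i^\vee$, with $r_0$ independent of $i$. Let $\mu(r)$ denote the multiplicity of the trivial character in $r$. Take $\alpha\ne1$ close to $1$.

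*The Hodge factor.* The jumps of $D_i$ come in pairs $(j,-1-j)$ with $j\ge0$. By Proposition 3.2(ii), replacing two jumps $0$ by such a pair multiplies $U$ by
$$\frac{j!}{\nabla^j}\cdot\frac{p\nabla^{j+1}}{(-1)^jj!}=(-1)^jp\nabla .$$
Together with multiplicativity, this gives
$$U(D_{i,\alpha})=\varepsilon_H(V_i)\,(p\nabla)^{\dim r_0/2}\,U(N(r_0)_\alpha)\,U(P(s_i)_\alpha).\tag{4.2}$$

*The hyperbolic factor.* We claim that for every $s$,
$$U(P(s)_\alpha)=\kappa^{\dim s}\det s(-1)\,(-1)^{\mu(s\oplus s^\vee)}.\tag{4.3}$$
We may assume that $s$ is irreducible. For generic $s$, the claim follows from Lemma 3.5 and Proposition 3.2(iv).

Otherwise $s$ is a character with $s(p)\in p^{\mathbb Z}$, so it is the Weil representation of a rank one de Rham lattice $M$. Fix $\beta\ne1$ in $1+\varpi\mathcal O$, and consider the congruent lattices
$$T=M\oplus M^\vee,\qquad T'=M_\beta\oplus(M_\beta)^\vee .$$
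Their Lagrangians have the form $I\oplus I^\perp$ and $I'\oplus I'^\perp$. Here $I,I'\subset H^1(\bar M)$ both have dimension $\dim H^0(\bar M)+\dim\mathfrak t(M)$. It follows that $\delta(T,T')=0$.

The two lattices have the same jumps, so Propositions 3.2(ii) and 4.1 give
$$U(P(s)_\alpha)/U(P(s_\beta)_\alpha)=(-1)^{\mu(s\oplus s^\vee)}.$$
Since $s_\beta$ is generic, (4.3) follows.

*The root number.* By definition, $\varepsilon(V)=\varepsilon(r(V))\det(-\varphi\mid D_{\rm st}/D_{\rm cris})$. The form $\langle x,Ny\rangle$ on $D_{\rm st}/D_{\rm cris}$ is symmetric, nondegenerate and preserved by $\varphi$. The determinant of an orthogonal transformation is $(-1)^e$, where $e$ is the multiplicity of the eigenvalue $-1$. So the determinant above is $(-1)^{\mu(r(V))-\nu(V)}$. Also $\varepsilon(s\oplus s^\vee)=\det s(-1)$ [De]. Thus
$$\varepsilon(V_i)(-1)^{\nu(V_i)}=\varepsilon(r_0)(-1)^{\mu(r_0)}\cdot\det s_i(-1)\,(-1)^{\mu(s_i\oplus s_i^\vee)}.\tag{4.4}$$

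Equations (4.2)–(4.4) give
$$U(D_{1,\alpha})/U(D_{2,\alpha})=(-1)^{\nu(V_1)+\nu(V_2)}\,\hat\varepsilon(V_1)/\hat\varepsilon(V_2).$$
Comparison with Proposition 4.1 finishes the proof. ∎

## 5. Proof of Theorem 2

For a congruent local pair, put
$$\mathfrak a(T_1,T_2)=(-1)^{\delta(T_1,T_2)}\hat\varepsilon(V_1)\hat\varepsilon(V_2).$$
This sign is multiplicative in direct sums. It is also unchanged by induction from $K$ to $\mathbb Q_p$. Indeed, Shapiro's isomorphism preserves $H^1_f$, the filtered $L$-space $D_{\rm dR}$ is unchanged, and root numbers are inductive in degree zero.

For a congruent global pair, (G1) and (G2) give
$$\operatorname{def}(V_1)\operatorname{def}(V_2)=\prod_{v\mid p}\mathfrak a(T_{1,v},T_{2,v}).\tag{5.1}$$

### 5.1 CM representations

Normalize class field theory so that the cyclotomic character of $K$ is $x\mapsto N_{K/\mathbb Q_p}(x)|x|_K$. Let $K'/K$ be a quadratic extension, with conjugation $c$ and quadratic character $\omega$. Call a smooth character $\xi$ of $K'^\times$ *admissible* if $\xi|_{K^\times}=\omega|\cdot|_K$.

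Let $\Phi$ contain exactly one of each pair $\{\sigma,\sigma c\}$ of embeddings $K'\to\bar L$. The character $\xi_\Phi=\xi\prod_{\sigma\in\Phi}\sigma$ restricts to $\omega\chi$ on $K^\times$. It takes unit values because $K'^\times/K^\times$ is compact, so it is a character of $G_{K'}$. The lattice
$$T(\xi,\Phi)=\mathrm{Ind}_{K'}^K\,\mathcal O(\xi_\Phi)$$
has determinant $\chi$. It is symplectic and de Rham, with Weil representation $\mathrm{Ind}_{K'}^K\xi$.

**Lemma 5.1.** *If $\xi_\Phi\equiv\xi'_{\Phi'}\pmod\varpi$, then $\mathfrak a(T(\xi,\Phi),T(\xi',\Phi'))=1$.*

*Proof.* By weak approximation and Krasner's lemma, there is a totally real field $F$ with a single prime $v$ above $p$ and $F_v=K$. Choose a CM quadratic extension $M/F$ with $M_v=K'$. Write $\mathbb A_F^\times$ and $\mathbb A_M^\times$ for the finite ideles. Let $\mathcal U$ be a small $c$-stable compact open subgroup of the prime-to-$p$ part of $\mathbb A_M^\times$.

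The subgroup $M^\times\mathbb A_F^\times K'^\times\mathcal U$ is open of finite index. Define a character on it to be trivial on $M^\times\mathcal U$, equal to $\omega_{M/F}\chi$ on $\mathbb A_F^\times$, and equal to $\xi_\Phi$ on $K'^\times$.

To see that this is well defined, suppose $m=axu$ with $m\in M^\times$, $a\in\mathbb A_F^\times$, $x\in K'^\times$ and $u\in\mathcal U$. Then $m/m^c$ is a unit whose archimedean absolute values are all $1$, so it is a root of unity. It equals $1$ because $\mathcal U$ is small. Hence $m$, $x$ and $u$ are fixed by $c$. Now $\omega_{M/F}\chi$ is trivial on $F^\times$, being totally even, and it is trivial on $\mathcal U\cap\mathbb A_F^\times$. So the prescriptions agree.

Extend this character to a character $\Psi$ of $\mathbb A_M^\times/M^\times$. In the same way, $\xi'_{\Phi'}/\xi_\Phi$ extends to a character of $\mathbb A_M^\times/M^\times\mathbb A_F^\times$ with values in the divisible group of principal units of $\bar L$. Multiplying $\Psi$ by it gives a character $\Psi'\equiv\Psi$ with local component $\xi'_{\Phi'}$.

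The characters $\Psi$ and $\Psi'$ come from algebraic Hecke characters whose infinity types are the CM types $\Phi$ and $\Phi'$. Their inductions to $G_F$ are congruent. They are the self-dual representations of CM Hilbert newforms of parallel weight two and trivial central character. Both defects are $1$ by (G3). Since $v$ is the only prime above $p$, (5.1) proves the lemma. ∎

### 5.2 Induction

Let $\mathcal W_0\subset\mathcal W$ be the subgroup of classes $r(V_1')-r(V_2')$, where $(T_1',T_2')$ runs through the congruent pairs over $\mathbb Q_p$ with $\mathfrak a(T_1',T_2')=1$.

**Lemma 5.2.** *The class of every symplectic Weil representation lies in $\mathcal W_0$.*

*Proof.* Self-dual constituents of odd multiplicity in a symplectic representation are symplectic. So we may assume that $r$ is irreducible. Then $r\otimes|\cdot|^{-1/2}$ is irreducible with trivial determinant, and hence has finite image.

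Serre's induction theorem [Ma, Part III] says that a symplectic character of a finite group is an integral combination of characters induced from two kinds: sums $\theta+\theta^{-1}$ with $\dim\theta=1$, and two-dimensional quaternion characters. The latter have determinant $1$ and are induced from a subgroup of index two. It therefore suffices to treat the class $[\xi]$ of $\mathrm{Ind}_{K'}^{\mathbb Q_p}\xi$, where $\xi$ is admissible for some $K'/K$.

Fix $K'/K$. Lemma 5.1 gives $[\xi]-[\xi']\in\mathcal W_0$ in two cases:

* if $\xi'/\xi\equiv1$, by taking $\Phi'=\Phi$;
* if $\xi'/\xi\equiv\sigma/\sigma c$, by taking $\Phi\ni\sigma$ and replacing $\sigma$ by $\sigma c$ to obtain $\Phi'$.

The map $x\mapsto x/x^c$ identifies $K'^\times/K^\times$ with the group of norm one elements. The prime-to-$p$ quotient of that group embeds in the residue field. Hence the reduction of $\sigma/\sigma c$ generates $\mathrm{Hom}(K'^\times/K^\times,\bar{\mathbb F}_p^\times)$. It follows that $[\xi]$ modulo $\mathcal W_0$ is independent of the admissible character $\xi$.

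If $K'/K$ is unramified, take $\xi$ unramified. Then $\mathrm{Ind}_{K'}^K\xi$ is reducible with determinant $|\cdot|_K$. So it has the form $\theta\oplus\theta^\vee$, and $[\xi]=0$.

If $K'/K$ is ramified, take $\xi$ tame. Then $\xi^c/\xi$ is unramified, with value $\xi(-1)=\pm1$ at a uniformizer. If it is trivial, then again $[\xi]=0$. Otherwise $\mathrm{Ind}_{K'}^K\xi$ is irreducible and invariant under the unramified quadratic twist. It is then induced from an admissible character of the unramified quadratic extension of $K$, and that case has been treated. ∎

*Proof of Theorem 2.* By induction to $\mathbb Q_p$, we may assume $K=\mathbb Q_p$. By Lemma 5.2, there is a congruent pair $(T_1',T_2')$ with $\mathfrak a(T_1',T_2')=1$ and
$$r(V_1')-r(V_2')=r(V_1)-r(V_2)\quad\text{in }\mathcal W.$$
Proposition 4.2 applies to $(T_1\oplus T_2',\ T_2\oplus T_1')$. By multiplicativity, $\mathfrak a(T_1,T_2)=1$. ∎

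## 6. Global consequences

We need the following standard lemma.

**Lemma 6.1.** *If two symplectic representations have isomorphic semisimplified reductions, then after enlarging $L$ they contain congruent symplectic lattices.*

*Proof.* In either representation, take a stable lattice $M$ that is maximal subject to $M\subset M^\sharp$, where $M^\sharp$ is the dual lattice. Then $\varpi M^\sharp\subset M$. After adjoining $\sqrt\varpi$, the lattice $T=M+\sqrt\varpi M^\sharp$ is self-dual.

Suppose that $\bar T$ has an irreducible isotropic subrepresentation $I$. Write $T=T_+\oplus T_0\oplus T_-$, where $T_\pm$ are isotropic, dual to each other and orthogonal to $T_0$, and $T_+$ lifts $I$. Adjoin a cube root $u$ of a uniformizer. The lattice $u^{-1}T_+\oplus T_0\oplus uT_-$ is stable and self-dual, with reduction $I\oplus I^\perp/I\oplus I^\vee$.

Repeat inside $I^\perp/I$. A symplectic module with no nonzero isotropic subrepresentation is semisimple, so we reach a semisimple reduction. Finally, since $p$ is odd, Schur's lemma shows that any two symplectic forms on a semisimple $\bar{\mathbb F}_p$-representation are equivalent. ∎

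*Proof of Theorem 3.* By Lemma 6.1, Theorem 2 and (5.1), $\operatorname{def}(V)$ depends only on the semisimplified reduction of $V$. It is also multiplicative in $V$.

Let $\varrho$ be an Artin representation. Finiteness of class groups gives $H^1_f(F,\varrho)=0$. Dirichlet's unit theorem gives
$$\dim H^1_f(F,\varrho^\vee)=\sum_{v\mid\infty}\dim\varrho^{G_v}-\dim\varrho^{G_F}.$$
Hence $\chi_f(\varrho\oplus\varrho^\vee)\equiv\sum_{v\mid\infty}\dim\varrho^{G_v}\pmod2$. By global reciprocity,
$$\varepsilon(\varrho\oplus\varrho^\vee)=(-1)^{\#\{v\mid\infty\}\dim\varrho}\prod_{v\nmid\infty}\det\varrho_v(-1)=(-1)^{\sum_{v\mid\infty}\dim\varrho^{G_v}}.$$
So $\operatorname{def}(\varrho\oplus\varrho^\vee)=1$.

If $\Sigma(V_1)=\Sigma(V_2)$, then $[\bar V_1]-[\bar V_2]=x+x^\vee$ for a virtual mod $p$ representation $x$. By the surjectivity of Brauer's decomposition map, $x=[\bar\varrho_2]-[\bar\varrho_1]$ for Artin representations $\varrho_i$. The two representations $V_i\oplus\varrho_i\oplus\varrho_i^\vee$ then have the same semisimplified reduction. Thus $\operatorname{def}(V_1)=\operatorname{def}(V_2)$. Taking $V_2=0$ gives the last assertion. ∎

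*Proof of Theorem 1 and Corollary 4(1).* Any polarization makes $V_pA$ symplectic. We have $\chi_f(V_pA)=s_p(A)$ by [BK]. We have $\varepsilon(V_pA)=w(A/F)$ because $\varepsilon_H=1$ and the $p$-adic and $\ell$-adic Weil–Deligne representations of $A$ are compatible [Fo2]. Apply Theorem 3. ∎

*Proof of Corollary 4(2).* By local–global compatibility, including at $p$ (see [Sk]), $\varepsilon(V)$ is the sign of the functional equation. If $\bar V$ is reducible over $\bar{\mathbb F}_p$, its constituents are $\theta$ and $\theta^\vee$, so $\Sigma(V)=\varnothing$.

Otherwise $\bar V$ is also the reduction of $V_g(1)$ for a newform $g$ of parallel weight two ([Hi]; compare the proof of [BKNO, Theorem 6.18]). The central character of $g$ is congruent to $1$, so it has odd order. After twisting by its inverse square root of $p$-power order, we may assume it is trivial. Now apply Theorem 3 and (G3). ∎

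*Proof of Corollary 4(3).* The irreducible mod $3$ representations of $\mathrm{GL}_2(\mathbb F_3)$ on which $-1$ acts as $-1$ are the standard representation and its twist by the determinant. So $V$ has the same semisimplified reduction as a sum of copies of $V_3E$ and $V_3E'$, where $E'$ is the quadratic twist of $E$ by $-3$. Apply Theorem 3 and (G3). ∎

Finally, we return to signed Selmer groups, with the notation of [AL].

**Corollary 6.2.** *Let $E_1[p]\cong E_2[p]$ over $F$, and assume hypotheses (NA) and (SS) of [AL]. For each curve, choose a cotorsion signed Selmer group over $F^{\rm cyc}$, with $\lambda$-invariant $\lambda_i$. Assume (S+) if a plus sign occurs. Let $m_i$ be the number of primes of $F$ above $p$ at which $E_i$ is split multiplicative. Then*
$$\lambda_i+m_i+\sum_{w\in S'(F^{\rm cyc})}\operatorname{corank}_{\mathbb Z_p}H^1(F^{\rm cyc}_w,E_i[p^\infty])$$
*has the same parity for $i=1$ and $i=2$.*

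*Proof.* By [AL, Proposition 4.2.1], $\lambda_i\equiv s_p(E_i)\pmod2$. Apply Theorem 1 and factor the ratio of root numbers. The primes above $p$ contribute $(-1)^{m_1-m_2}$. By [AAS, Theorem 5.7], the other primes contribute the displayed coranks, since each has an odd number of primes above it in $F^{\rm cyc}$. ∎
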